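\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title{Random walk on the simple symmetric exclusion process\\ at every density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a nearest-neighbor walker on $\Z$ whose drift depends on whether its current site is occupied in a stationary symmetric exclusion process of density $\rho$. Its law of large numbers was known except at one critical density. We prove it for every $\rho\in(0,1)$, with a polynomial rate, and show that the speed is a locally H\"older continuous function of $\rho$. We also prove that directional transience implies non-zero speed. Consequently, at the critical density the speed vanishes, the walker is recurrent, and $|X_n|\le n^{1-c}$ for all large $n$. No symmetry or perturbative assumption is made. The same results hold when the environment is a Poisson cloud of independent random walks.
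\end{abstract}

\noindent Mathematics Subject Classification (2020): 60K37, 60K35, 82C41

\noindent{\bf Keywords:} Random walks, dynamic random environments, critical density, renormalization

\section{Introduction}

A random walk in a static one-dimensional environment can be transient and still have zero speed, because it spends most of its time in rare traps \cite{So}. When the environment is a conservative particle system the traps eventually dissolve, but slowly, and it is not clear which static phenomena survive.

We study this question for the simple symmetric exclusion process (SSEP) and the Poisson cloud of random walks (PCRW), both in equilibrium with density $\rho$. The walker $(X_n)$ steps to the right with probability $p_\bullet$ from an occupied site and with probability $p_\circ$ from an empty one. Otherwise it steps to the left. We write $\PP^\rho$ for the joint law of walker and environment.

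Hil\'ario, Kious and Teixeira \cite{HKT} proved a law of large numbers (LLN) outside two densities $\rho_-\le\rho_+$, and a central limit theorem (CLT) outside $[\rho_-,\rho_+]$. Conchon-Kerjan, Kious and Rodriguez \cite{CKR} then showed that these densities have a common value $\rho_c$. It remained open whether the speed exists at $\rho_c$, whether it jumps there, and whether the critical walker is recurrent. We answer these questions. Here is a short form of the main result, Theorem~\ref{t:main}.

\begin{theorem}\label{t:intro}
There is a continuous non-decreasing function $v\colon(0,1)\to[-1,1]$ such that, for every $\rho\in(0,1)$,
\[
X_n/n\to v(\rho),\qquad \PP^\rho\text{-almost surely.}
\]
If $v(\rho)=0$, then almost surely the walker is recurrent and $|X_n|\le n^{1-c}$ for all large $n$, where $c>0$ is an absolute constant.
\end{theorem}

Combined with \cite{HKT,CKR}, this gives a dichotomy at every density. The walker is either ballistic with Gaussian fluctuations, or recurrent with zero speed, and the second case occurs for at most one $\rho$. We do not determine the order of the fluctuations at that density. Our exponent $c$ is very small, and the question of diffusivity at $\rho_c$ remains open.

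\subsection{Related work}

Limit theorems in perturbative regimes were obtained by renormalization and renewal arguments in \cite{HS} for the SSEP and in \cite{HHSST} for the PCRW. The non-perturbative LLN of \cite{HKT} builds on a method of Blondel, Hil\'ario and Teixeira \cite{BHT}. At $\rho_c$, the LLN and recurrence were known for the SSEP with $p_\bullet=1-p_\circ$, where symmetry forces $\rho_c=1/2$ and zero speed; see \cite[Theorem 2.2]{HKT} and \cite[Corollary 1.3]{CKR}. Continuity of $v$ at $\rho_c$ was open even in that case.

The introduction of \cite{CKR} lists as open problems the existence and value of $v(\rho_c)$, recurrence at $\rho_c$, (H\"older) continuity of $v$, and any bound on the critical fluctuations. Conchon-Kerjan and Palaniappan \cite{CP} recently extended the LLN to environments with drift, again leaving out the critical density. For symmetric, positively associated environments with sufficiently fast mixing, a polynomial lower bound on the fluctuations is proved perturbatively in \cite{BHKT}, where a polynomial upper bound is posed as a problem.

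We use the coalescing paths of \cite{BHT,HKT} and crossing events like those of \cite{BHKT}. Other borrowed ideas are credited where they appear.

\subsection{Overview of the proof}

In \cite{HKT,CKR}, correlations in time are controlled by slightly changing the density (sprinkling, see also \cite{BT}). This loses the information at $\rho_c$ itself. We work at a fixed density and proceed in four steps.

\begin{enumerate}
\item We decouple events in disjoint time intervals without sprinkling, by expanding them in orthogonal polynomials of the configuration at an intermediate time. This yields a finite-size criterion: if $\PP^\rho(X_t\le0)\le t^{-300}$ for one large $t$, the walker is ballistic.
\item We show that backtracking improves itself. If a walker started at a fixed point retreats by $w_0$ only with a small \emph{constant} probability, then much longer retreats are unlikely to any polynomial order, even when they may start at any time.
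\item We deduce that a transient walker satisfies the criterion.
\item We show that the criterion also holds if the expected width crossed in time $T$ is at least $T^{1-c}$. At many scales the paths then move at nearly their maximal speed, which leaves no room for backtracking, and step 2 applies.
\end{enumerate}
Step 3 gives recurrence at zero speed. Step 4 gives an LLN that is locally uniform in $\rho$, and hence continuity.

\section{Mathematical setting and main results}

\subsection{Environments}

Both environments $\eta=(\eta_t(x))$ are stationary and reversible, and we define them for all positive and negative times.

For the SSEP, the variables $\eta_0(x)$ are i.i.d.\ Bernoulli$(\rho)$. Each edge carries an independent Poisson clock of a fixed rate $\nu>0$, and the contents of its endpoints are exchanged when it rings. Following the content of a site through these exchanges gives a \emph{stirring trajectory}.

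For the PCRW, the variables $\eta_0(x)$ are i.i.d.\ Poisson with mean $\lambda=-\log(1-\rho)$. The particles perform independent discrete-time lazy simple symmetric random walks, with a fixed holding probability in $(0,1)$.

In both cases a site is occupied with probability $\rho$, and environments with different densities can be coupled monotonically. A single trajectory $Z$ started at $0$ satisfies, for $t\ge1$ and $g\ge0$,
\begin{equation}\label{e:Z}
\sup_x\PP(Z_t=x)\le \frac C{\sqrt t},\qquad \PP\Big(\sup_{s\le t}|Z_s|\ge g\Big)\le Ce^{-g/\sqrt t}.
\end{equation}

\subsection{The random walker}

Fix $0<p_\circ<p_\bullet<1$ and let $X_0=0$. Given $\eta$ and its own past, the walker moves at time $n$ by $+1$ with probability $p_\bullet$ if $\eta_n(X_n)>0$, and with probability $p_\circ$ if $\eta_n(X_n)=0$. Otherwise it moves by $-1$. We call it \emph{recurrent} if it visits every site infinitely often.

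\subsection{Main theorems}

\begin{theorem}\label{t:main}
There is an absolute constant $c\in(0,1)$ such that, for either environment, there is a non-decreasing function $v\colon(0,1)\to[-1,1]$ with the following properties.
\begin{enumerate}
\item[(a)] For every compact $\mathcal K\subset(0,1)$ and all large enough $n$,
\[
\sup_{\rho\in\mathcal K}\PP^\rho\big(|X_n-nv(\rho)|>n^{1-c}\big)\le n^{-2}.
\]
\item[(b)] The function $v$ is locally H\"older continuous with exponent $c/3$.
\item[(c)] If $v(\rho)=0$, the walker is $\PP^\rho$-almost surely recurrent.
\end{enumerate}
\end{theorem}

Theorem~\ref{t:intro} follows by the Borel--Cantelli lemma. The proof of Theorem~\ref{t:main} does not rely on the theorems of \cite{HKT,CKR}. They enter only in the next statement.

\begin{corollary}\label{c:phase}
The speed vanishes at no more than one density. If it takes both signs, then $v(\rho_c)=0$ for a unique $\rho_c\in(0,1)$, and the walker is recurrent at $\rho_c$. Whenever $v(\rho)\ne0$, the process $(X_{\lfloor nt\rfloor}-ntv(\rho))/\sqrt n$, $t\ge0$, converges in law to a non-degenerate Brownian motion.
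\end{corollary}

\begin{proof}
Let $\rho_-=\sup\{\rho:v(\rho)<0\}$ and $\rho_+=\inf\{\rho:v(\rho)>0\}$, with $\sup\emptyset=0$ and $\inf\emptyset=1$. By \cite[Theorem 1.2]{CKR} (see Appendix B there for the PCRW), the speed is strictly increasing off these two points. Being continuous, $v$ is strictly increasing on $(0,1)$. The first two claims follow from Theorem~\ref{t:main}. By \cite[Theorem 2.1]{HKT}, the functional CLT holds for $\rho\notin[\rho_-,\rho_+]$. By continuity, this covers every $\rho$ with $v(\rho)\neq0$.
\end{proof}

\section{Graphical construction and backbone of the proof}

From now on $\rho$ lies in a fixed compact set $\mathcal K\subset(0,1)$, and we write $\PP=\PP^\rho$. Constants $C$, and the thresholds implicit in the word ``large'', may depend on $\mathcal K$ and on the model. Unless stated otherwise they are uniform in $\rho\in\mathcal K$. Times are integers, and \emph{dyadic} means a power of two. The inequality $p_\circ<p_\bullet$ is used only for the monotonicity of $v$. Every other statement therefore has a mirror image, with left and right exchanged.

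\subsection{Coupled paths and crossings}

Let $\LL=\{(x,n)\in\Z^2:x+n\text{ even}\}$, and let $(U_{x,n})$ be independent uniform variables on $[0,1]$. The arrow at $(x,n)\in\LL$ points right if $U_{x,n}\le p_\bullet$ and $\eta_n(x)>0$, or if $U_{x,n}\le p_\circ$ and $\eta_n(x)=0$. Otherwise it points left. For $z=(x,s)\in\LL$, the \emph{path} $(X^z_n)_{n\ge s}$ starts from $X^z_s=x$ and follows the arrows. We take $X=X^{(0,0)}$.

The law of the paths is invariant under shifts by $\LL$. Paths merge when they meet, so
\begin{equation}\label{e:order}
\text{if two paths satisfy $Y_n\le Y'_n$, then $Y_m\le Y'_m$ for all $m\ge n$.}
\end{equation}
An event is \emph{supported} on $D\subset\R^2$ if it is determined by the variables $\eta_n(x)$ and $U_{x,n}$ with $(x,n)\in D$.

An interval $[y,y+w]\subset\R$ is \emph{crossed to the left} during $[s,s+t]$ if some path has $Y_n\ge y+w$ and $Y_{n'}\le y$, with $s\le n\le n'\le s+t$. For such a path, let $e$ be the first time after $n$ at which $Y\le y$, and let $d$ be the last time before $e$ at which $Y\ge y+w$. We call $[d,e]$ the \emph{passage} of the interval. Looking only at the passage shows that the crossing event is supported on $[y-1,y+w+1]\times[s,s+t)$. Crossings to the right are defined symmetrically. Set
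\begin{align*}
b(w,t)&=\sup_{y,s}\PP\big([y,y+w]\text{ is crossed to the left during }[s,s+t]\big),\\
q(w,t)&=\sup_{y,s}\PP\big([y,y+w]\text{ is not crossed to the right during }[s,s+t]\big),\\
\beta(w,t)&=\PP\big(X_n\le-w\text{ for some }n\le t\big),
\end{align*}
where $t=\infty$ is allowed in $\beta$.

For $z=(x,s)\in\LL$, let $S(z,t)\in\{0,\dots,t\}$ be the largest $w$ such that $[x,x+w]$ is crossed to the right during $[s,s+t]$. The event $\{S(z,t)=w\}$ is supported on $[x,x+w]\times[s,s+t)$. Write
\[
S_t=S((0,0),t),\qquad a(t)=\E S_t,
\]
and let $S^-_t$ and $a^-(t)$ be the mirror quantities. Rounding endpoints to $\LL$ gives
\begin{equation}\label{e:round}
q(w,t)\le\PP(S_t<w+2),\qquad b(w+2,t)\le\PP(S^-_t\ge w)\le b(w,t).
\end{equation}

The following zero-one law is of the type proved in \cite{OS}.

\begin{lemma}\label{l:01}
Either $X$ is almost surely recurrent, or $X_n\to+\infty$ almost surely, or $X_n\to-\infty$ almost surely.
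\end{lemma}

\begin{proof}
Each step has conditional probability bounded below, so a walker that visits one site infinitely often is almost surely recurrent. Hence one of the three behaviors occurs almost surely. If $X_n\to+\infty$ with positive probability, then by ergodicity under spatial shifts there is almost surely an even $x\le0$ such that $X^{(x,0)}$ is bounded below. By \eqref{e:order}, $X$ is almost surely bounded below, so $X_n\to+\infty$ almost surely. The other direction is symmetric.
\end{proof}

\subsection{Structure of the proof}

We call a time $t$ \emph{good} if $\PP(X_t\le0)\le t^{-300}$. Theorem~\ref{t:main} rests on three propositions.

\begin{proposition}\label{p:crit}
If $t$ is large and good, then $\PP(X_n<n/(4t))\le n^{-20}$ for all $n\ge t^3$.
\end{proposition}

\begin{proposition}\label{p:trans}
If $X_n\to+\infty$ almost surely, then there are arbitrarily large good times.
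\end{proposition}

\begin{proposition}\label{p:fast}
There is an absolute constant $c_1\in(0,1/10)$ with the following property. If $T$ is large and dyadic and $a(T)\ge T^{1-c_1}$, then there is a good time in $[T^{1/2},T]$.
\end{proposition}

They are proved in Sections~\ref{s:crit}, \ref{s:trans} and \ref{s:fast}, and combined in Section~\ref{s:final}.

\section{Lateral and vertical decoupling}

Part (a) below is a variant of the lateral decoupling of \cite[Proposition 4.1]{HKT}. It treats only disjoint time intervals, but works down to the diffusive scale. Part (b) replaces sprinkling. Bounding Fourier coefficients by the probability that variables are read is an idea from noise sensitivity \cite{BKS,SS}.

\begin{proposition}\label{p:dec}
Let $I,I'$ be intervals, $s\in\Z$ and $t,\Delta\ge1$.
\begin{enumerate}
\item[(a)] If $A$ is supported on $I\times[s,s+t)$, $B$ is supported on $I'\times[s-t,s)$ and $\operatorname{dist}(I,I')\ge g$, then
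\[
|\Cov(1_A,1_B)|\le Ce^{-g/(4\sqrt t)}.
\]
\item[(b)] Let $A$ be supported on $I\times[s+\Delta,s+\Delta+t)$ and $B$ on $\R\times(-\infty,s)$. Put $\theta=(|I|+\sqrt t)/\sqrt\Delta$. Then $|\Cov(1_A,1_B)|\le C\sqrt\theta$ and, for all $r\in[1/2,1)$ and $d\ge1$,
\[
\PP(A\cap B)\le C_{r,d}\big((\PP(A)\PP(B))^r+\theta^d\big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Take $s=0$, and put $f_A=\PP(A\mid\eta_0)$ and $f_B=\PP(B\mid\eta_0)$. By the Markov property, $\PP(A\cap B)=\E[f_Af_B]$. Expand these functions in the orthonormal basis $(\chi_M)$ of products of one-site orthogonal polynomials. The index $M$ is a finite subset of $\Z$ for the SSEP and a finite multiset for the PCRW, and $\chi_M$ has degree $|M|$.

Let $\pi_A(M)$ be the probability that the trajectories started at time $0$ from the points of $M$ all visit the box supporting $A$. These are stirring trajectories for the SSEP and independent walks for the PCRW. We claim that
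\begin{equation}\label{e:fourier}
\hat f_A(M)^2\le\pi_A(M)\,\omega_A(M),\qquad\text{where }\omega_A\ge0\text{ and }\sum_M\omega_A(M)\le1 .
\end{equation}

\medskip\noindent{\bf Case I: the SSEP.}
Condition on the clocks and the uniform variables. Then $1_A$ is a function $F$ of $\eta_0$ restricted to the set $J$ of sites whose trajectories visit the box. Thus $\hat f_A(M)=\E[\hat F(M)1_{M\subset J}]$. The Cauchy--Schwarz inequality gives \eqref{e:fourier} with $\omega_A(M)=\E[\hat F(M)^2]$.

\medskip\noindent{\bf Case II: the PCRW.}
The forward trajectories form a Poisson process $\Gamma$ with intensity $\lambda\sum_xP_x$, where $P_x$ is the law of a walk started at $x$. Let $F=\PP(A\mid\Gamma)$. Its chaos kernels are $F_k=\E[D^kF]/k!$, where $D$ is the add-one-point difference operator, and by \cite[Chapter 18]{LP},
\[
\sum_{k\ge0}k!\,\lambda^k\sum_{\mathbf x\in\Z^k}\int F_k^2\,dP_{\mathbf x}=\E[F^2]\le1,\qquad P_{\mathbf x}=P_{x_1}\otimes\dots\otimes P_{x_k}.
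\]
Adding a particle at $x$ to $\eta_0$ amounts to adding a $P_x$-distributed trajectory to $\Gamma$. So the $k$-th kernel of $f_A$ is $\mathbf x\mapsto\int F_k\,dP_{\mathbf x}$. For $|M|=k$ this gives
\[
\hat f_A(M)^2=k!\,\lambda^k\sum_{\mathbf x}\Big(\int F_k\,dP_{\mathbf x}\Big)^2,
\]
where $\mathbf x$ runs over the distinct orderings of $M$. Since $F_k$ vanishes unless all $k$ trajectories visit the box, Cauchy--Schwarz again gives \eqref{e:fourier}.

\medskip
To prove (a), note that by reversibility \eqref{e:fourier} also holds for $B$, with backward trajectories. Hence
\[
|\Cov(1_A,1_B)|\le\sum_{M\ne\emptyset}|\hat f_A(M)\hat f_B(M)|\le\sup_x\sqrt{\pi_A(\{x\})\,\pi_B(\{x\})}.
\]
Every $x$ is at distance at least $g/2$ from $I$ or from $I'$, so (a) follows from \eqref{e:Z}.

For (b), we first show that
\begin{equation}\label{e:pi}
\pi_A(M)\le C_k\theta^k\qquad\text{whenever }|M|\ge k.
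\end{equation}
It suffices to take $|M|=k$. Let $h(y)$ be the probability that a trajectory located at $y$ at time $\Delta$ visits the box. By \eqref{e:Z}, $\sum_yh(y)^{1/k}\le C_k(|I|+\sqrt t)$. With the first bound in \eqref{e:Z}, this gives $\pi_A(\{x\})\le C\theta$, which proves \eqref{e:pi} for the PCRW.

For the SSEP, let $J'$ be the set of positions at time $\Delta$ of the trajectories that visit the box. It is independent of the clocks before time $\Delta$. By Liggett's inequality \cite[Proposition VIII.1.7]{Li}, the probability that $k$ stirring trajectories all lie in a given set at time $\Delta$ is at most the product of the individual probabilities. So $\pi_A(M)\le\E[(C|J'|/\sqrt\Delta)^k]$. Minkowski's inequality bounds the $L^k$ norm of $|J'|$ by $\sum_yh(y)^{1/k}$, and \eqref{e:pi} follows.

Let $\Pi$ be the orthogonal projection onto polynomials of degree less than $k$. By \eqref{e:fourier} and \eqref{e:pi},
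\[
\|f_A-\Pi f_A\|_2\le C_k\theta^{k/2}.
\]
The case $k=1$ is the covariance bound.

Now take $k=2d$. Polynomials of degree less than $k$ in i.i.d.\ Bernoulli or Poisson variables satisfy $\|Q\|_p\le C_{k,p}\|Q\|_2$ for $2\le p<\infty$. This is the standard hypercontractive estimate, see \cite[Section 3.2]{MOO}. Its constant depends only on $k$, $p$ and the ratio of the $L^p$ and $L^2$ norms on one-site polynomials of degree less than $k$, so it is uniform on $\mathcal K$. With $p=1/(1-r)$ and $0\le f\le1$ we obtain
\[
\|\Pi f\|_2^2=\E[f\,\Pi f]\le\|f\|_{1/r}\|\Pi f\|_p\le C(\E f)^r\|\Pi f\|_2 .
\]
Since $\E[f_Af_B]\le\|\Pi f_A\|_2\|\Pi f_B\|_2+\|f_A-\Pi f_A\|_2$, this proves (b).
\end{proof}

\begin{corollary}\label{c:dec}
Let $A_1,\dots,A_j$ have probability at most $p$. Suppose they are supported on boxes of width at most $w$ and duration at most $t$, separated by time gaps of at least $\Delta$. With $\theta=(w+\sqrt t)/\sqrt\Delta$ and any $d\ge1$,
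\begin{align}
\PP(A_1\cap\dots\cap A_j)&\le p^j+Cj\sqrt\theta,\label{e:multi1}\\
\PP(A_1\cap\dots\cap A_j)&\le C_{j,d}\,(p^{j/2}+\theta^d).\label{e:multi2}
\end{align}
\end{corollary}

\begin{proof}
We may assume $\theta\le1$. Apply Proposition~\ref{p:dec}(b) repeatedly, with $A$ the latest event and $B$ the intersection of the earlier ones. For \eqref{e:multi2}, choose $r$ with $r^j=1/2$ and use $2d$ in place of $d$. The resulting exponent of $p$ is at least $jr^j$, and that of $\theta$ is at least $2dr^j$.
\end{proof}

\section{The finite-size criterion}\label{s:crit}

The following renormalization is of the kind used in \cite{HHSST,HKT}, except that the density stays fixed.

\begin{proof}[Proof of Proposition~\ref{p:crit}]
Set
\[
L_0=t,\quad L_{k+1}=L_k^4,\qquad u_0=1/t,\quad u_{k+1}=u_k-36L_k^{-3/2}.
\]
Since $t$ is large, $u_k\ge1/(2t)$ for all $k$. Call $(y,s)$ \emph{$k$-slow} if some path with $Y_s\in[y,y+L_k]$ has $Y_{s+L_k}-Y_s<u_kL_k$. This event is supported on a box of width $3L_k$ and duration $L_k$. Let $p_k$ be the supremum of its probability over $(y,s)$. We show by induction that $p_k\le L_k^{-298}$. For $k=0$ this is a union bound, as $t$ is good.

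Write $L=L_k$, and suppose that a path witnesses that $(y,s)$ is $(k+1)$-slow. Cut it into $L^3$ pieces of duration $L$. Each piece starts in a cell of the grid $(y,s)+L\Z^2$, and at most $3L^6$ cells can be involved. Call a piece slow if its displacement is less than $u_kL$.

There are ten slow pieces separated by time gaps of at least $L^{5/2}$. Indeed, otherwise a greedy selection shows that the slow pieces have total duration at most $18L^{5/2}$. The total displacement would then be at least $u_kL^4-36L^{5/2}=u_{k+1}L_{k+1}$. So ten grid points, separated in this way, are $k$-slow. By \eqref{e:multi2} with $\theta\le4L^{-1/4}$,
\[
p_{k+1}\le C(3L^6)^{10}\big(p_k^5+L^{-1490}\big)\le CL^{-1430}\le L_{k+1}^{-298}.
\]

Given $n\ge t^3$, choose $k$ with $L_k^3\le n<L_k^{12}$. Up to time $n$ the walker can meet at most $n^2$ cells of the grid $L_k\Z^2$. None of them is $k$-slow, except with probability $n^2L_k^{-298}\le n^{-20}$. In that case $X_n\ge(n-L_k)/(2t)-L_k\ge n/(4t)$.
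\end{proof}

\section{Transience implies ballisticity}\label{s:trans}

\subsection{A recursive inequality for backtracking}

The next proposition is the core of the argument. A crossing is either mostly completed in half of the allotted time, or it contains two well-separated smaller crossings. This alternative is in the spirit of the chaining in \cite[Section 10]{Bi}.

\begin{proposition}\label{p:back}
For $\gamma\in(0,1)$ and $\alpha>0$ there are $\epsilon>0$ and $C_*<\infty$, depending on $\gamma$ and $\alpha$, with the following property. If $w_0\ge1$, $T\le\infty$ and $\beta(w_0,T)\le\epsilon$, then
\[
b(w,t)\le\big(C_*w_0t^\gamma/w\big)^\alpha\qquad\text{for all $w>0$ and all dyadic $t\le T$.}
\]
\end{proposition}

\begin{proof}
We may increase $\alpha$, so assume $\alpha\ge6/\gamma$. Put $\mu=2^{-\gamma/2}$, $\xi=(1-\mu)/2$ and $C_*=100/\xi$. Write $m=w/(C_*w_0t^\gamma)$. We prove $b(w,t)\le m^{-\alpha}$ by induction on $t$. This is trivial if $m\le1$ or $w>t$. So assume $m>1$ and $w\le t$. In particular $t\ge w\ge100$ and $m\le t$.

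For notational simplicity, let a path $Y$ cross $[0,w]$ to the left during $[0,t]$. The argument is the same at any location. Let $[\sigma,\sigma']$ be its passage of the middle interval $[\xi w,(1-\xi)w]$, which has length $\mu w$.

If $\sigma'-\sigma\le t/4$, this passage lies in $[0,t/2]$, $[t/4,3t/4]$ or $[t/2,t]$. By induction, the probability that such a path exists is at most
\[
3\,b(\mu w,t/2)\le3\cdot2^{-\gamma\alpha/2}m^{-\alpha}\le\tfrac12m^{-\alpha}.
\]
Let $E$ be the event that there is a crossing with $\sigma'-\sigma>t/4$. It remains to prove that $\PP(E)\le\frac12m^{-\alpha}$. We give two bounds.

\medskip\noindent{\bf First bound.}
On $E$, one of the times $s\in\{t/4,t/2,3t/4\}$ lies in $(\sigma,\sigma')$. Then $Y_s>\xi w$, and $Y$ later reaches $(-\infty,0]$. Let $x$ be the largest integer with $x\le\xi w$ and $(x,s)\in\LL$. By \eqref{e:order}, the path $X^{(x,s)}$ also reaches $(-\infty,0]$ by time $t$. Since $x\ge\xi w-2\ge w_0$, we get
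\begin{equation}\label{e:E1}
\PP(E)\le3\beta(w_0,T)\le3\epsilon .
\end{equation}

\noindent{\bf Second bound, for large $m$.}
Let $n$ be the dyadic number in $[m^{1/10},2m^{1/10})$, and cut $[0,t]$ into $n$ time windows of length $\tau=t/n$. Cut each of $[(1-\xi)w,w]$ and $[0,\xi w]$ into $n$ subintervals of length $w'=\xi w/n$.

At integer times strictly inside the passage of a subinterval, $Y$ lies in the interior of that subinterval. Each of the $n-1$ inner window endpoints is therefore strictly inside at most one such passage. So on each side some subinterval is crossed within a single window. The passage on the right side begins by time $\sigma$, and the one on the left side ends no earlier than $\sigma'$. On $E$, the two windows are thus separated by a gap of at least $t/4-2\tau\ge t/8$.

It follows that $E$ is covered by at most $n^4$ events $A\cap B$. Here $A$ and $B$ are left crossings of width $w'$ and duration $\tau$, and their supports are at least $t/8$ apart in time and $w/2$ apart in space. By induction,
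\[
\PP(A),\ \PP(B)\le(\xi m/n)^{-\alpha}\le Cm^{-0.9\alpha}.
\]
If $w\ge\sqrt{nt}$, Proposition~\ref{p:dec}(a) bounds their covariance by $Ce^{-\sqrt n/8}$. If $w<\sqrt{nt}$, then $w'+2+\sqrt\tau\le C\sqrt{t/n}$, so Proposition~\ref{p:dec}(b) applies with $\theta\le C/\sqrt n$. Take $r=3/4$ and $d=40\alpha$ there. In both cases,
\[
\PP(E)\le Cm^{0.4}\big(m^{-1.35\alpha}+m^{-2\alpha}\big),
\]
where $C$ depends on $\gamma$ and $\alpha$ but not on $w_0$, $w$ or $t$.

\medskip
The second bound gives $\PP(E)\le\frac12m^{-\alpha}$ for all $m$ above some $m_*(\gamma,\alpha)$. For $m\le m_*$ the same follows from \eqref{e:E1} if we choose $\epsilon=m_*^{-\alpha}/6$.
\end{proof}

\subsection{Producing a good time}

\begin{lemma}\label{l:good}
For $\kappa\in(0,1]$ there is $\epsilon(\kappa)>0$ with the following property. Let $t$ be dyadic and large in terms of $\kappa$. If
\[
q(t^\kappa,t)\le0.9\qquad\text{and}\qquad\beta(t^{\kappa/2},t^4)\le\epsilon(\kappa),
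\]
then $t^4$ is good.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{p:back} with $\gamma=\kappa/16$, $\alpha=6000/\kappa$ and $w_0=t^{\kappa/2}$. This defines $\epsilon(\kappa)$ and gives
\[
b(t^\kappa/2,t^4)\le(Ct^{-\kappa/4})^\alpha\le t^{-1300}.
\]

Next, place in $[0,t^3]$ a number $\lceil2\log t\rceil$ of windows of length $t$, with gaps of at least $t^{5/2}$. An interval that is not crossed during $[0,t^3]$ is not crossed in any window. So \eqref{e:multi1} with $\theta\le Ct^{-1/4}$ gives $q(t^\kappa,t^3)\le t^{-1/9}$. Now place in $[0,t^4]$ a number $j=30000$ of windows of length $t^3$, with gaps of at least $t^{7/2}$. Again $\theta\le Ct^{-1/4}$, and \eqref{e:multi2} gives $q(t^\kappa,t^4)\le t^{-1300}$.

Let $w=t^\kappa/2$. Suppose that during $[0,t^4]$ neither $[-w,0]$ nor $[0,w]$ is crossed to the left, while $[-w,w]$ is crossed to the right. Then $X$ stays above $-w$. By \eqref{e:order} it reaches $[w,\infty)$, and afterwards it stays positive. Hence $\PP(X_{t^4}\le0)\le3t^{-1300}\le t^{-1200}$.
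\end{proof}

\subsection{Proof of Proposition~\ref{p:trans}}

In this subsection $\rho$ is fixed and constants may depend on it. Transience gives $\beta(w,\infty)\to0$ as $w\to\infty$. By Lemma~\ref{l:good} and \eqref{e:round}, it suffices to find $\kappa>0$ such that
\begin{equation}\label{e:poly}
\PP(S_t\ge t^\kappa+2)\ge1/10\quad\text{for arbitrarily large dyadic }t.
\end{equation}
If \eqref{e:poly} holds with $\kappa=1/4$, we are done. Otherwise $\PP(\max_{n\le t}X_n\ge t^{1/3})\le1/10$ for all large dyadic $t$, and we assume this from now on.

Fix an even $h>0$ with $\beta(h,\infty)\le1/100$. Say that $(w,t)$ is \emph{attained} if $\PP(X_t\ge w)\ge1/2$. We claim that there is a dyadic constant $K$ such that, for even $w\ge4h$ and large dyadic $t$,
\begin{equation}\label{e:att}
(w,t)\text{ is attained}\quad\Longrightarrow\quad(2w-3h,16Kt)\text{ is attained}.
\end{equation}

For $z=(x,s)\in\LL$, let $G_z$ be the event that $X^z$ stays within distance $t^{1/3}$ of $x$ during $[s,s+t]$ and that $X^z_{s+t}\ge x+w$. If $(w,t)$ is attained, then $\PP(G_z)\ge\frac12-\frac1{10}-\frac1{100}>\frac13$. Consider two groups of points,
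\[
z_j=(-h,jKt)\quad(0\le j\le5),\qquad z_j=(w-2h,jKt)\quad(6\le j\le11).
\]
By \eqref{e:multi1}, each group contains a point at which $G_{z_j}$ occurs, except with probability $2((2/3)^6+CK^{-1/4})$. This is at most $1/4$ once $K$ is large. Also, except with probability $13/100$, none of the thirteen paths started from $(0,0)$ and from the points $z_j+(w,t)$ ever retreats by $h$ from its starting position.

Suppose all these events occur, and use \eqref{e:order}. The walker stays above $-h$. A success in the first group pushes it to at least $w-h$, after which it stays above $w-2h$. A success in the second group then pushes it to at least $2w-2h$, after which it stays above $2w-3h$. This proves \eqref{e:att}.

By transience, $(4h,t_0)$ is attained for some large dyadic $t_0$. By \eqref{e:att}, so is $((2^k+3)h,(16K)^kt_0)$ for every $k$. As $S_t\ge X_t$, this gives \eqref{e:poly} for any $\kappa<\log2/\log(16K)$. \qed

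\section{Nearly linear crossings}\label{s:fast}

\subsection{Subadditivity}

Fix $n$, let $g=\lceil n^{0.51}\rceil$, and let $t,K\ge1$ and $h\ge0$ be integers with $K(t+h)\le2n$. From $z_0=(x_0,0)\in\LL$ we build a \emph{chain} of points $z_i=(x_i,s_i)$. Here $s_i=i(t+h)$, and $x_{i+1}$ is the smallest integer with
\[
x_{i+1}\ge x_i+S(z_i,t)+g\qquad\text{and}\qquad z_{i+1}\in\LL.
\]
Put $\Sigma_i=\sum_{j<i}S(z_j,t)$.

\begin{lemma}\label{l:chain}
For large $n$, the law of $\Sigma_K$ is within total variation distance $n^{-10}$ of the law of a sum of $K$ independent copies of $S_t$. If $h=0$, then $S(z_0,Kt)\le\Sigma_K+K(g+1)$.
\end{lemma}

\begin{proof}
The event $\{x_i=x,\ \Sigma_i=y\}$ is supported on $[x_0,x-g]\times[0,s_i)$. The event $\{S((x,s_i),t)=y'\}$ is supported on $[x,x+t]\times[s_i,s_i+t)$. Apply Proposition~\ref{p:dec}(a) and sum over the polynomially many triples $(x,y,y')$. This shows that the law of $(\Sigma_i,S(z_i,t))$ is within $n^{-12}$ of the product of the laws of $\Sigma_i$ and $S_t$. The first claim follows by induction on $i$.

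For the second claim, we show by induction that $x_0+S(z_0,s_i)\le x_i$. Consider a path that has visited $(-\infty,x_0]$ between time $0$ and a time $m\in(s_i,s_{i+1}]$. By the induction hypothesis it was at or below $x_i$ at some time in $[s_i,m]$. So at time $m$ it is at most $x_i+S(z_i,t)\le x_{i+1}$.
\end{proof}

Taking $K=2$ and $n=t$ gives $a(2t)\le2a(t)+Ct^{0.51}$. Hence, with $\bar a(t)=a(t)+t^{0.8}$,
\begin{equation}\label{e:mono}
\bar a(2t)\le2\bar a(t)\qquad\text{for all large }t.
\end{equation}

\begin{lemma}\label{l:nbu}
There is an absolute constant $C_0$ such that, for large $t$ and all $w\ge t^{0.6}$,
\[
\E S_t^2\le C_0\big(a(t)+t^{0.51}\big)^2,\qquad q(w,t)\le\frac{2w}{a(t)},\qquad b(4w,t)\le b(w,t)^2+t^{-10}.
\]
\end{lemma}

\begin{proof}
Let $g=\lceil t^{0.51}\rceil$, and let $y,\ell\ge0$ be integers. Let $\sigma$ be the first time $m$ at which $S_m\ge y$. The event $\{\sigma=m\}$ is supported on $[0,y]\times[0,m)$. If it occurs and $S_t\ge y+g+1+\ell$, then $S((x,m),t)\ge\ell$, where $x\in\{y+g,y+g+1\}$ has the parity of $m$. Summing over $m\le t$ and using Proposition~\ref{p:dec}(a),
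\begin{equation}\label{e:nbu}
\PP(S_t\ge y+g+1+\ell)\le\PP(S_t\ge y)\,\PP(S_t\ge\ell)+t^{-10}.
\end{equation}
Iterating, $\PP(S_t\ge j(\ell+g+1))\le\PP(S_t\ge\ell)^j+jt^{-10}$.

With $\ell=\lceil2a(t)\rceil$ we have $\PP(S_t\ge\ell)\le1/2$, which gives the first bound since $S_t\le t$. Summing over $j$ for general $\ell$ gives
\[
a(t)\,\PP(S_t<\ell)\le(\ell+g+1)(1+t^{-7}).
\]
With $\ell=\lceil w\rceil+2$ and \eqref{e:round}, this is the second bound. The third follows from \eqref{e:round} and the mirror image of \eqref{e:nbu}.
\end{proof}

\subsection{Scales of almost linear growth}

As in \cite{BHT,HKT}, we use that a path travelling at the maximal speed cannot make up for a delay.

\begin{lemma}\label{l:linear}
For $\epsilon\in(0,1)$ there are an integer $L\ge1$ and $\delta>0$, depending only on $\epsilon$, with the following property. Let $t$ be dyadic and large in terms of $\epsilon$. If
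\[
a(t)\ge t^{0.9}\qquad\text{and}\qquad2^La(2^{-L}t)\le(1+\delta)a(t),
\]
then $b(\epsilon a(t),t/2)\le\epsilon$.
\end{lemma}

\begin{proof}
Put $W=a(t)$, fix a dyadic $N\ge100/\epsilon$, and require $2^L\ge N$ and $\delta\le1$. For $1\le j\le N$, apply Lemma~\ref{l:chain} with $n=t$ and $j2^L/N$ blocks of duration $2^{-L}t$. Using the second moment bound of Lemma~\ref{l:nbu}, we get
\[
\E\big(S_{jt/N}-jW/N\big)^+\le\zeta W,\qquad\zeta=\delta+C_12^{-L/2}+o(1),
\]
where $C_1$ is absolute and $o(1)\to0$ as $t\to\infty$. Since $\E S_t=W$, also $\E(W-S_t)^+\le\zeta W$.

Choose an even integer $D\in[W/N,2W/N]$. Consider the $O(N^2)$ grid points $z\in D\Z\times(t/N)\Z$ that lie in $[-2W,2W]\times[-2t,2t]$. Take $L$ large and $\delta$ small in terms of $\epsilon$. By Markov's inequality, with probability at least $1-\epsilon$ all grid points satisfy
\begin{equation}\label{e:grid}
S(z,t)\ge W-W/N,\qquad S(z,jt/N)\le(j+1)W/N\quad(1\le j\le N).
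\end{equation}
Assume \eqref{e:grid}. Rounding to the grid gives a speed limit: for every path $Y$, all $|y|\le W$, $|n|\le2t$ and $0\le n'-n\le0.9t$,
\begin{equation}\label{e:limit}
Y_n\le y\quad\Longrightarrow\quad Y_{n'}\le y+W(n'-n)/t+5W/N .
\end{equation}

By translation invariance, it suffices to rule out a path $Y'$ with $Y'_{n_1}\ge\epsilon W$ and $Y'_{n_2}\le2$, where $0\le n_1\le n_2\le t/2$. Suppose it exists. Choose the grid point $(x,s)$ with
\[
0\le(\epsilon/2-1/4)W-x<D,\qquad0\le n_1-t/4-s<t/N .
\]
By \eqref{e:grid}, some path $Y$ has $Y_n\le x$ and $Y_{n'}\ge x+W-W/N$, with $s\le n\le n'\le s+t$. By \eqref{e:limit}, $n'-n>0.9t$, so $n\le n_1\le n_2\le n'$. By \eqref{e:limit} again,
\[
Y_{n_1}\le\epsilon W/2+6W/N<Y'_{n_1}.
\]
Hence $Y_{n_2}\le2$ by \eqref{e:order}. Since $n'-n_2\le3t/4$, the speed limit gives $Y_{n'}\le3W/4+6W/N$. But $Y_{n'}\ge3W/4+\epsilon W/2-3W/N$, which contradicts $N\ge100/\epsilon$.
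\end{proof}

\subsection{Proof of Proposition~\ref{p:fast}}

Let $L$ and $\delta$ be given by Lemma~\ref{l:linear} for $\epsilon_0=10^{-6}$. Fix $\phi\in(0,1/10]$ with $2^{\phi L}<1+\delta$, and put $c_1=\phi/400$. These constants are absolute. Let $T=2^N$ satisfy $a(T)\ge T^{1-c_1}$.

\medskip\noindent{\bf Step 1: choosing a scale.}
Put $u_k=2^{-k}\bar a(2^k)\le2$. By \eqref{e:mono}, $u_k$ is non-increasing for large $k$. For $N/200\le k\le N$ we thus have $u_k\ge2^{-c_1N}\ge2^{-k/20}$. Consequently
\begin{equation}\label{e:big}
a(2^k)\ge2^{0.9k}\quad\text{and}\quad a(2^k)=(1-o(1))\,\bar a(2^k)\qquad(N/200\le k\le N).
\end{equation}

The numbers $d_k=\log_2(u_{k-1}/u_k)$, for $N/200<k\le N$, are non-negative and have sum at most $1+c_1N$. Consider the integer intervals in this range on which the mean of $d$ exceeds $\phi$. A minimal subfamily with the same union covers each point at most twice. So the union has at most $2(1+c_1N)/\phi=N/200+2/\phi$ points, and some $k\in[N/100,N/50]$ lies outside it.

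For this $k$ we have $u_{k-L}\le2^{\phi L}u_k$. By \eqref{e:big}, Lemma~\ref{l:linear} applies at time $2^k$. Set
\[
t_i=16^i\,2^{k-1},\qquad w_i=8^i\epsilon_0a(2^k),\qquad0\le i\le i_*,
\]
where $i_*$ is the largest index with $t_{i_*}\le T$. Then $b(w_0,t_0)\le\epsilon_0$ and $w_i\ge t_i^{0.6}$. The choice of $k$ also gives $\bar a(t_i)\ge16^{(1-\phi)i}\,\bar a(t_0)\ge12^i\bar a(t_0)$. With \eqref{e:mono} and \eqref{e:big}, this yields $a(t_i)\ge12^ia(2^k)/4$. By Lemma~\ref{l:nbu},
\begin{equation}\label{e:qi}
q_i:=q(w_{i+1}+2,t_i)\le72\,\epsilon_0(2/3)^i .
\end{equation}

\noindent{\bf Step 2: left crossings.}
Cut a time interval of length $16t$ into $16$ windows of length $t$, and consider a leftward passage of $[y,y+w]$. If it contains a whole window, then by \eqref{e:order} the interval $[y-1,y+w+1]$ is not crossed to the right in that window. Otherwise the passage contains at most one window endpoint, and one half of $[y,y+w]$ is crossed within a single window. Therefore
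\[
b(w,16t)\le16\,q(w+2,t)+32\,b(w/2,t).
\]
Write $b_i=b(w_i,t_i)$. By \eqref{e:qi} and Lemma~\ref{l:nbu},
\[
b_{i+1}\le32b_i^2+2000\,\epsilon_0(2/3)^i .
\]
Since $b_0\le\epsilon_0=10^{-6}$, induction gives $b_i\le\frac1{250}(2/3)^i$ for all $i\le i_*$.

\medskip\noindent{\bf Step 3: conclusion.}
Fix $i\le i_*$. Suppose that, for every $j\in[i,i_*]$, during $[0,t_j]$ the interval $[-w_i,w_j-w_i]$ is not crossed to the left and the interval $[-w_i,w_{j+1}-w_i]$ is crossed to the right. By induction on $j$ and \eqref{e:order}, the walker stays above $-w_i$ up to time $t_j$ and reaches $w_{j+1}-w_i$ by that time. Hence
\[
\beta(w_i,t_{i_*})\le\sum_{j=i}^{i_*}(b_j+q_j)\le(2/3)^i .
\]
Choose a constant $i$ for which this is at most the number $\epsilon(2/3)$ of Lemma~\ref{l:good}, and let $t=2^{\lfloor N/5\rfloor}$. For large $T$ we have $t^4\le t_{i_*}$ and $w_i\le8^iT^{1/50}\le t^{1/3}$. So $\beta(t^{1/3},t^4)\le\epsilon(2/3)$. Moreover $q(t^{2/3},t)\le2t^{2/3-0.9}\le0.9$, by Lemma~\ref{l:nbu} and \eqref{e:big}. By Lemma~\ref{l:good}, the time $t^4\in[T^{1/2},T]$ is good. \qed

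\section{Proof of Theorem~\ref{t:main}}\label{s:final}

By \eqref{e:mono} and its mirror image, the limits
\[
v^+(\rho)=\lim_{k\to\infty}2^{-k}a(2^k),\qquad v^-(\rho)=\lim_{k\to\infty}2^{-k}a^-(2^k)
\]
exist in $[0,1]$. We define $v=v^+-v^-$.

\subsection{Law of large numbers}

Let $n$ be large and let $t\in[n^{0.8},n^{0.9}]$ be dyadic. Apply Lemma~\ref{l:chain} with $h=0$ and $K=\lceil n/t\rceil$. The gaps contribute $K(g+1)\le Cn^{0.71}$, and $Kt^2\le2n^{1.9}$. So Hoeffding's inequality gives
\begin{equation}\label{e:upper}
\PP\big(S_n>na(t)/t+n^{0.96}\big)\le n^{-5},
\end{equation}
and likewise for $S^-_n$. Recall that $-S^-_n\le X_n\le S_n$. Let $T$ be the dyadic number in $(\frac12n^{1/20},n^{1/20}]$.

\medskip\noindent{\bf Case 1: $a(T)$ and $a^-(T)$ are both less than $T^{1-c_1}$.}
By \eqref{e:mono}, the numbers $v^\pm$, $a(t)/t$ and $a^-(t)/t$ are all at most $2T^{-c_1}$. By \eqref{e:upper}, $|X_n-nv|\le Cn^{1-c_1/20}$ except with probability $2n^{-5}$.

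\medskip\noindent{\bf Case 2: $a(T)\ge T^{1-c_1}$.}
The case $a^-(T)\ge T^{1-c_1}$ is symmetric. Propositions~\ref{p:fast} and \ref{p:crit} give
\begin{equation}\label{e:ball}
\PP\big(X_m<m/(4T)\big)\le m^{-20}\qquad\text{for all }m\ge T^3 .
\end{equation}
In particular $v^-=0$. Indeed, if $v^->0$, the mirror images of the same propositions would give $\PP(X_m<0)\to1$.

Put $m_0=\lceil\sqrt n\rceil$. By \eqref{e:ball} and a union bound over starting points, except with probability $n^{-6}$,
\begin{equation}\label{e:unif}
X_{s+m}-X_s\ge m/(4T)\qquad\text{for all $0\le s\le n$ and $m\ge m_0$.}
\end{equation}
On this event the walker never retreats by more than $m_0$ from a position it holds by time $n$.

Build the chain with $x_0=-2m_0$, $h=\lceil n^{0.6}\rceil$ and $K=\lfloor n/(t+h)\rfloor$. We claim that \eqref{e:unif} implies $X_{s_i}\ge x_i+m_0$ for all $i\le K$. This holds for $i=0$. If it holds for some $i<K$, then $X\ge x_i$ throughout $[s_i,s_i+t]$. By \eqref{e:order}, $X$ reaches $x_i+S(z_i,t)$ during that interval. At least $h$ further steps remain until time $s_{i+1}$, so
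\[
X_{s_{i+1}}\ge x_i+S(z_i,t)+h/(4T)\ge x_{i+1}+m_0 .
\]
This proves the claim, and thus $X_n\ge x_K\ge\Sigma_K-2m_0$. Since $n-Kt\le2n^{0.9}$, Lemma~\ref{l:chain} and Hoeffding's inequality give the lower bound matching \eqref{e:upper}. Altogether,
\begin{equation}\label{e:two}
\PP\big(|X_n/n-a(t)/t|>n^{-0.04}\big)\le n^{-3}\qquad\text{for dyadic }t\in[n^{0.8},n^{0.9}].
\end{equation}

The derivation of \eqref{e:two} used only \eqref{e:ball} and $T\le n^{1/20}$. So \eqref{e:two} holds with any $n'\ge n$ in place of $n$. For dyadic $t\ge n^{0.85}$, apply it with $n'=\lceil t^{1.2}\rceil$ to both $t$ and $2t$. This gives
\[
\Big|\frac{a(t)}t-\frac{a(2t)}{2t}\Big|\le2t^{-0.04},\qquad\text{and by summation}\qquad\Big|\frac{a(t)}t-v\Big|\le Ct^{-0.04}.
\]
Inserting a dyadic $t\in[n^{0.85},n^{0.9}]$ in \eqref{e:two}, we find $|X_n-nv|\le Cn^{0.97}$ except with probability $n^{-3}$.

\medskip
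All thresholds are uniform in $\rho\in\mathcal K$, so the two cases prove (a) with $c=c_1/40$.

\subsection{Continuity and recurrence}

By (a), $|\E^\rho X_n/n-v(\rho)|\le2n^{-c}$ for large $n$, uniformly on $\mathcal K$. Couple the environments with densities $\rho<\rho'$ monotonically, and use the same uniform variables. Since $p_\circ<p_\bullet$, the walker at density $\rho'$ is never to the left of the other one. So $v$ is non-decreasing.

The two walkers agree up to time $n$ unless some point of $[-n,n]\times[0,n)$ is occupied in only one of the environments. This has probability at most $3n^2(\rho'-\rho)$. Hence, for $\rho,\rho'\in\mathcal K$ and large $n$,
\[
|v(\rho')-v(\rho)|\le4n^{-c}+6n^2(\rho'-\rho).
\]
Taking $n$ of order $(\rho'-\rho)^{-1/3}$ proves (b).

Finally, suppose that the walker is not almost surely recurrent. By Lemma~\ref{l:01} and symmetry, we may assume that $X_n\to+\infty$ almost surely. Proposition~\ref{p:trans} provides a large good time $t$, and Proposition~\ref{p:crit} then gives $v(\rho)\ge1/(4t)>0$. This proves (c). \qed

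\end{document}
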